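\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\begin{document}

\baselineskip=18pt

\newcommand{\psp}{\vspace{0.4cm}}
\newcommand{\ptl}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\lmd}{\lambda}
\newcommand{\es}{\epsilon}
\newcommand{\Dlt}{\Delta}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{{\cal A}}
\newcommand{\LL}{{\cal L}}
\newcommand{\wt}{\mathrm{wt}\,}
\newcommand{\rd}{\mathrm{Res}\,}

\begin{center}{\LARGE \bf Classification of Simple Weighted Conformal}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}{\LARGE \bf Superalgebras of Polynomial Growth}\end{center}
\vspace{0.3cm}

\begin{center}{\Large \bf Abstract}\end{center}

{\small We prove that a finitely generated simple weighted conformal superalgebra of polynomial growth either comes from a simple linearly compact Lie superalgebra or is a classical algebra of quadratic expressions in finitely many generalized free fields. No Virasoro element, current subalgebra or finite module is assumed. This solves Kac's problem on simple conformal algebras of finite growth for finitely generated algebras graded by conformal weights that are bounded below. For conformal algebras with positive integral weights, the resulting list is $\mathrm{Cur}\,\mathfrak{g}$, $\mathrm{Vir}$, $w_{1+\infty}$, $gc_{N,P}$, $oc_{N,P}$ and $spc_{N,P}$.}

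\section{Introduction}

Conformal superalgebras encode the singular parts of operator product expansions (cf. [K1]). The simple ones of finite rank over $\C[\ptl]$ were determined in [DK] and [FK]. Kac [K2, Section 6.3] posed the problem of classifying the simple conformal algebras of finite growth. Xu [X] defined finite growth for algebras graded by conformal weight, and built six families of finitely generated simple examples of infinite rank from quadratic free fields. One would like to know what else can occur. In this paper, we answer this question for finitely generated algebras whose weights are bounded below.

The base field is $\C$ unless stated otherwise. Subspaces are $\mathbb{Z}_2$-graded. Formulas are written for even elements, and the usual sign rule is understood. A {\it conformal superalgebra} is a $\mathbb{Z}_2$-graded $\C[\ptl]$-module $R$ with an even bracket $[a_\lmd b]=\sum_{j\geq 0}\lmd^ja_{(j)}b/j!\in R[\lmd]$ such that
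$$[\ptl a_\lmd b]=-\lmd[a_\lmd b],\quad [a_\lmd b]=-[b_{-\lmd-\ptl}a],\quad [a_\lmd[b_\mu c]]=[[a_\lmd b]_{\lmd+\mu}c]+[b_\mu[a_\lmd c]].\eqno(1.1)$$
It is {\it simple} if it is nonabelian and has no nontrivial ideal. It is {\it weighted} if
$$R=\bigoplus_{\al\in\mathbb{Q}}R^{(\al)},\qquad \ptl R^{(\al)}\subset R^{(\al+1)},\qquad R^{(\al)}{}_{(j)}R^{(\gm)}\subset R^{(\al+\gm-j-1)}.\eqno(1.2)$$
We write $\wt a=\al$ for $a\in R^{(\al)}$, and $R_{\leq n}=\bigoplus_{\al\leq n}R^{(\al)}$. We say that $R$ is of {\it polynomial growth} if there are positive constants $C$ and $d$ with
$$\dim R_{\leq n}\leq Cn^d\qquad\mbox{for}\;\;n\geq 1.\eqno(1.3)$$
In particular, the weights are then bounded below. The $(1+\mathbb{N}/2)$-weighted algebras of finite growth in the sense of [X] satisfy (1.3) with $d=2$.

Two kinds of examples are defined in Section 2.2. An algebra of {\it Cartan type} is reconstructed from a simple linearly compact Lie superalgebra, a grading and a derivation. An algebra of {\it free-field type} is a general linear, queer, orthosymplectic or periplectic algebra of conformal operators on a free $\C[\ptl]$-module of finite rank.
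\psp

{\bf Main Theorem}. {\it Every finitely generated simple weighted conformal superalgebra of polynomial growth is of Cartan type or of free-field type.}
\psp

This is a conformal counterpart of Mathieu's theorem [M] on simple graded Lie algebras. For conformal algebras with positive integral weights, Corollary 5.1 turns it into the list given in the abstract.

Let us compare it with earlier results. Simple associative conformal algebras of linear growth were classified by Retakh [R] in the unital case and by Kolesnikov [Ko] in general. In the Lie case, Boyallian, Kac and Liberati [BKL] conjectured that $gc_{N,P}$, $oc_{N,P}$ and $spc_{N,P}$ exhaust the infinite irreducible subalgebras of $gc_N$. De Sole and Kac [DeK] treated the irreducible subalgebras normalized by the $sl_2$-part of a Virasoro element, and Zelmanov [Z] treated algebras containing $\mathrm{Cur}\,sl_2$. The paper [XYL] concerns gradings by $\C[\ptl]$-submodules of rank at most one. The recent work [CLY] on the Kac--van de Leur conjecture starts from a Virasoro subalgebra and leads to conformal algebras of finite rank. We assume neither a finite module nor a distinguished subalgebra. This generality is needed already for the algebras $R_{k\times k,\ell}$ of [X], which have no nonzero element of weight $\leq 2$ when $\ell\geq 3$.

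The proof measures which powers of $z-z'$ annihilate the matrix coefficients of a product $c(z)c'(z')$ of two fields in the adjoint module. If the required power is sublinear in the weight, we show that it is bounded, and we obtain a subalgebra of finite codimension in the annihilation algebra. Otherwise, polynomial growth bounds the number of fields that can act at mutually separated points. Fixing all but one of these points leads to a module of finite rank, from which the algebra can be read off.

Section 2 contains the two constructions and some general lemmas. The two cases above are treated in Sections 3 and 4. In Section 5, we complete the classification.

\section{Constructions and General Lemmas}

From now on, $R$ is a finitely generated simple weighted conformal superalgebra with $\dim R_{\leq n}<\infty$ for all $n$. Its weights have a common denominator. It is spanned by the products $a_{(j)}b$, and it is free over $\C[\ptl]$ because torsion is central. We fix a positive integer $\be$ such that $B=R_{\leq\be}$ generates $R$. Elements and linear functionals are taken homogeneous unless the context says otherwise. Nonintegral exponents are rounded up. The letter $K$ denotes constants, which may change from line to line.

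\subsection{The Annihilation Algebra}

The {\it annihilation algebra} $\A$ of $R$ is spanned by symbols $a[f]$, bilinear in $a\in R$ and $f\in\C[t]$, with
$$(\ptl a)[f]=-a[f'],\qquad [a[f],b[g]]=\sum_{j\geq 0}\frac{1}{j!}(a_{(j)}b)[f^{(j)}g].\eqno(2.1)$$
It is a perfect Lie superalgebra, graded by $\wt a[t^m]=\wt a-m-1$, and $\ptl(a[f])=-a[f']$ is a surjective derivation. Put $\A^e=\C\ptl\ltimes\A$ and $U=U(\A)$.

By an {\it $R$-module} we mean a graded $\A^e$-module whose weights are bounded below. It is {\it nontrivial} if $\A$ acts nontrivially. Irreducibility always refers to graded submodules. The $\C[\ptl]$-torsion of an $R$-module is annihilated by $\A$ (cf. [DK]). The rule $a[t^m]v=a_{(m)}v$ makes $R$ an irreducible $R$-module.

Set $a(z)=\sum_{m\geq 0}a[t^m]z^{-m-1}$. This series determines $a$. The symbol $\rd$ means the residue in all variables not left explicit in the result, so that $\rd f(z)a(z)=a[f]$. A polynomial $F$ {\it kills} a series $\Psi$ if $\rd HF\Psi=0$ for all polynomials $H$. By (2.1),
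\begin{eqnarray*}
& &\rd G(z_1-y,...,z_s-y)g(y)\,[b_1(z_1),[\cdots[b_s(z_s),w(y)]\cdots]]\\
& &\qquad=\big(\rd G(z_1,...,z_s)\,b_1(z_1)\cdots b_s(z_s)w\big)[g].\hspace{4.6cm}(2.2)
\end{eqnarray*}
Hence a nested commutator of fields is killed by the $K$th power of the difference of any two of its variables. We call this {\it locality}. For $[a(z),b(y)]$ one may take $K=\wt a+\wt b+O(1)$. We shall use the following consequence of the binomial formula:

\begin{quote}
$(\ast)$ If $l,l'$ are linear forms and $(l-l')^K$ kills $\Psi$, then in $\rd l^nH\Psi$ with $n\geq K$, the factor $l^n$ can be replaced by $(l')^{n-K}$ times a polynomial of degree $K$.
\end{quote}

\subsection{Two Constructions}

{\it Cartan type}. Let $\LL=\prod_\al\LL^{(\al)}$ be a graded linearly compact Lie superalgebra, with an even continuous surjective derivation $\ptl$ of weight 1. Let $\hat{R}^{(\al)}$ be the space of linear maps $f\mapsto a[f]$ from $\C[t]$ to $\LL$ such that $a[t^m]\in\LL^{(\al-m-1)}$ and $\ptl(a[f])=-a[f']$. On $\hat{R}=\bigoplus_\al\hat{R}^{(\al)}$, define
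$$(\ptl a)[f]=-a[f'],\qquad (a_{(j)}b)[g]=\rd(z-y)^jg(y)[a(z),b(y)].\eqno(2.3)$$
Denote by $R(\LL,\ptl)$ the span of all these products. This is a graded form of the reconstruction functor of [BDK]. A conformal superalgebra is of {\it Cartan type} if it is isomorphic to some $R(\LL,\ptl)$ with $\LL={\cal S}$ or $\LL={\cal S}[[t]]$, where ${\cal S}$ is a simple linearly compact Lie superalgebra, possibly finite-dimensional. For instance, the formal vector fields on the line give $\mathrm{Vir}$.

{\it Free-field type}. Let $M\neq 0$ be a weighted free $\C[\ptl]$-supermodule of finite rank, and let $M^\vee$ be its conformal dual. The algebra of all conformal operators on $M$ is
$$gc(M)=M\otimes_\C M^\vee,\qquad (m\otimes m')_\lmd v=m'_{\lmd+\ptl}(v)\,m.\eqno(2.4)$$
Its adjoint module is the tensor product of the modules $M$ and $M^\vee$. Let $M'\subset M^\vee$ be a graded $\C[\ptl]$-submodule of full rank. The algebras of {\it free-field type} are the following.

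\begin{itemize}
\item[(F1)] The algebra $M\otimes M'$.
\item[(F2)] The elements of $M\otimes M'$ that supercommute with $J$. Here $J$ is an odd $\C[\ptl]$-linear operator of weight 0 on $M$, with $J^2=1$, whose transpose preserves $M'$.
\item[(F3)] The elements of $M\otimes M'$ that preserve a homogeneous conformal bilinear form on $M$. Here the form is even or odd, is supersymmetric or skew-supersymmetric, and identifies $M$ with $M'$. Under this identification, the algebra is $S^2M$ or $\Lambda^2M$.
\end{itemize}
The basis vectors of $M$ and $M'$ play the role of generalized free fields. The six families of [X] belong to (F1) and (F3). For even $M$, we get the algebras $gc_{N,P}$, $oc_{N,P}$ and $spc_{N,P}$ of [BKL], where $P$ is the homogeneous matrix of the inclusion $M'\subset M^\vee$.

\subsection{General Lemmas}

{\bf Lemma 2.1}. {\it (a) For $b\in R$, the element $b[f]$ is a finite sum of terms
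$$\rd G(z_1,...,z_r)f^{(s)}(z_r)\,[c_1(z_1),[\cdots[c_{r-1}(z_{r-1}),c_r(z_r)]\cdots]],\qquad r\geq 2,\;\;c_i\in B,\eqno(2.5)$$
where $G,r,s,c_i$ do not depend on $f$.

(b) There is $p_0$ such that the elements $c[t^p]$ with $c\in B$ and $p\leq p_0$ generate $\A$. Consequently $R=\sum c[t^p]R$, the sum being over these elements.

(c) For $b\in R$, relations (2.1) express $b[f]$ as a finite sum of terms $[c[t^jf^{(s)}],v[t^i]]$, where $c\in B$, $v\in R$, $i\leq p_0$, $j$ and $s$ do not depend on $f$.}
\psp

{\it Proof}. The $\C[\ptl]$-span of the right-normed products of at least two elements of $B$ is a nonzero ideal. So (a) follows from (2.2).

Take $f=t^m$ in (2.5). By $(\ast)$, we can move half of the power of $z_r$ to $z_1$. Thus, for $b\in B$, the element $b[t^m]$ is a Lie polynomial in elements $c[t^p]$ with $c\in B$ and $p\leq m/2+K$. Induction on $m$ and the equality $\A R=R$ give (b).

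By skew-symmetry, $v_{(p)}c\equiv\pm c_{(p)}v$ modulo $\ptl R$. By (b) and induction on weight, the elements $v_{(p)}c$ with $c\in B$ and $p\leq p_0$ generate $R$ over $\C[\ptl]$. Now (c) follows from $(v_{(p)}c)[f]=\rd(y-z)^pf(z)[v(y),c(z)].\qquad\Box$
\psp

The next lemma is a version of an argument that goes back to Block [Bl].
\psp

{\bf Lemma 2.2}. {\it Let $M$ be an irreducible $R$-module. Either $M$ is irreducible over $\A$, or $M=\C[\ptl]\otimes M_1$ for an $\A$-submodule $M_1$.}
\psp

{\it Proof}. A nonzero graded $\A$-submodule generates $M$ over $\C[\ptl]$, so it contains the lowest weight space $W$. Hence $M_1=UW$ is the unique irreducible $\A$-submodule. Put $M_j=\sum_{i<j}\ptl^iM_1$. The map $\ptl^j:M_1\rightarrow M_{j+1}/M_j$ is a surjective $\A$-homomorphism. If it is bijective for all $j$, the second alternative holds.

Otherwise, let $j\geq 1$ be the first index for which it is zero. Then $\ptl^jv\equiv\ptl^{j-1}Tv$ modulo $M_{j-1}$, for a unique linear operator $T$ on $M_1$. Applying $x\in\A$ gives $[T,x]=j[\ptl,x]$ on $M_1$. So $\ptl-T/j:M_1\rightarrow M$ is an $\A$-homomorphism of weight 1. Its image does not contain $W$, and hence is zero. Thus $M_1$ is $\ptl$-stable and $M=M_1.\qquad\Box$
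\psp

We now define the invariant that separates the two types. Let $\xi$ be a homogeneous linear functional on $R$, and let $c,c'\in R$. Denote by $\nu(\xi,c,c';D)$ the largest $N$ such that
$$\xi\circ\rd F(z,z')c(z)c'(z')\neq 0\eqno(2.6)$$
for some $F$ of degree $\leq D$ divisible by $(z-z')^N$. If there is no such $F$, put $\nu=0$. We call $R$ {\it thin} if $\nu(\xi,c,c';D)=o(D)$ for all $\xi,c,c'$, and {\it thick} otherwise. We also use the graded spaces
$$P(\gm,N,D)=\mbox{span}\,\{\rd F\,c(z)c'(z')w\mid c,c'\in R_{\leq\gm},\;w\in R_{\leq D},\;(z-z')^N\;\mbox{divides}\;F\},\eqno(2.7)$$
where $D=\infty$ is allowed.

\section{Conformal Superalgebras of Cartan Type}

In this section, we assume that $R$ is thin. No growth condition is needed.
\psp

{\bf Lemma 3.1}. {\it For each $\gm$, there is $N$ such that $P(\gm,N,\infty)\cap R_{\leq\gm}=0$.}
\psp

{\it Proof}. It suffices to fix $\xi,c,c'$ and show that, for large $N$, no $F$ divisible by $(z-z')^N$ satisfies (2.6). Suppose there is one, and take it of least degree $D\geq N$. By thinness, we may assume that $F=(z-z')^j(z')^{D-j}$ with $N\leq j\leq D/10$. By Lemma 2.1(b), there are $e\in B$ and $p\leq p_0$ with
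$$\rd(z-z')^j(z')^{D-j}y^p\;\xi\circ c(z)c'(z')e(y)\neq 0.\eqno(3.1)$$
By the minimality of $D$, this expression is unchanged if we replace $(z')^{D-j}$ by $(z'-y)^{D-j}$.

Put $n=\lfloor(D+p)/10\rfloor+1$, and consider test polynomials of degree $D+p$. By thinness, the residue vanishes on the multiples of $(z-z')^n$. It also vanishes on the multiples of $(z-y)^n(z'-y)^K$, since locality lets us interchange $c'(z')$ and $e(y)$. Hence it vanishes on the multiples of $(z'-y)^{2n+K}$. But $2n+K\leq D-j$ for large $N$, which contradicts (3.1).$\qquad\Box$
\psp

{\bf Lemma 3.2}. {\it The algebra $\A$ has a proper graded subalgebra of finite codimension.}
\psp

{\it Proof}. Let $\Phi$ be the span of the functionals $x\mapsto\xi(xu)$ on $\A$, where $u\in R$ and $\xi$ is a homogeneous functional on $R$. It is nonzero and stable under the coadjoint action. We first draw two consequences of Lemma 3.1.

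First, for each $\phi\in\Phi$ there is $N_1$ such that
$$\phi([c[t^m],\A])=0\qquad\mbox{for}\;\;c\in B,\;m\geq N_1.\eqno(3.2)$$
Indeed, $c_{(m)}u=0$ for large $m$, so we must show that $\xi(c_{(m)}v_{(i)}u)=0$ for all $v$ and $i$. By (2.2),
$$(c_{(m)}v_{(i)}u)[g]=-\rd(z-z')^m(y-z')^ig(z')\,[c(z),[u(z'),v(y)]].$$
Expand $g(z')$ at $y$ and use (2.2) again. We get $c_{(m)}v_{(i)}u\in\C[\ptl]P(\gm,m,\infty)$ for any $\gm\geq\be,\wt u$. By Lemma 3.1, $\xi$ vanishes on this space when $m$ is large.

Second, let $h$ be given. For all sufficiently large $\al$,
$$(z-z')^{\al-h}\;\;\mbox{kills}\;\;[c(z),[c'(z'),v[g]]]\qquad\mbox{for}\;\;c,c'\in B,\;v\in R_{\leq\al},\;g\in\C[t].\eqno(3.3)$$
Indeed, by (2.2) the relevant residues are sums of terms $r[f]$ with $r\in P(\be,\al-h,\infty)$ and $\wt r\leq h+2\be$.

Since $\A$ is perfect, there are a homogeneous $\phi_0\in\Phi$, an element $e\in B$ and an integer $p$ such that $\phi=\phi_0([e[t^p],\cdot\,])\neq 0$. The form $\phi([\cdot,\cdot])$ is then nonzero, and its radical is a proper graded subalgebra. We shall show that the form has finite rank. Choose $N_1$ so that (3.2) holds for both $\phi_0$ and $\phi$.

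Let $c,c'\in B$, $x=v[t^i]$ and $x'=v'[t^{i'}]$, where $i,i'\leq p_0$ and $\al=\wt v\leq\al'=\wt v'$. We claim that, if $\al$ is large,
$$\phi\big([[c[t^m],x],[c'[t^{m'}],x']]\big)=0\qquad\mbox{for all}\;\;m,m'.\eqno(3.4)$$
By homogeneity, we need only consider $m+m'=T$, for one integer $T=\al+\al'+O(1)$. Denote the left side by $\theta_m$, $0\leq m\leq T$.

Put $\tilde{x}=[c[t^m],x]$ and consider
\begin{eqnarray*}
\Psi(y,z')&=&\phi_0([e(y),[\tilde{x},[c'(z'),x']]])\\
&=&\phi_0([[e(y),\tilde{x}],[c'(z'),x']])+\phi_0([\tilde{x},[e(y),[c'(z'),x']]]).
\end{eqnarray*}
The second summand is killed by $(y-z')^{\al'}$, by (3.3). In the first, after multiplication by $(z')^{N_1}$, relation (3.2) moves $c'(z')$ onto $[e(y),\tilde{x}]$. Since $\tilde{x}$ involves only fields of weight $\leq\al+\be$, the result is again killed by $(y-z')^{\al'}$. So $(z')^{N_1}(y-z')^{\al'}$ kills $\Psi$. By (3.2), so does $y^{N_1}$, and hence so does $(z')^{\al'+2N_1}$. This gives
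$$\theta_m=0\qquad\mbox{for}\;\;0\leq m\leq\al-K_1,\eqno(3.5)$$
with $K_1$ independent of $v$ and $v'$.

Fix $h>|K_1|+1$. For $m\leq T-N_1$, relation (3.2) gives
$$\theta_m=-\phi\big([[c'[t^{T-m}],[c[t^m],x]],x']\big).$$
By (3.3), the finite differences of order $\lceil\al-h\rceil$ of the right side vanish. So on this range $\theta_m$ is a polynomial in $m$ of degree less than $\al-h$. By (3.5), it is zero. In the same way, $\theta_m$ is a polynomial of degree less than $\al'$ on the range $N_1\leq m\leq T$. It has $T-2N_1+1>\al'$ zeros there, so it is zero too. This proves (3.4).

By Lemma 2.1(c), the elements $[c[t^m],v[t^i]]$ with $i\leq p_0$ span $\A$. Those with $\wt v$ large span an isotropic subspace, by (3.4). By (3.2), those with $\wt v$ bounded span a finite-dimensional space modulo the radical. Here we use (3.2) with $B$ replaced by a larger $R_{\leq\gm}$, for which the proof is the same. Hence the radical has finite codimension.$\qquad\Box$
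\psp

We need the Cartan--Guillemin theorem for superalgebras [FK, Corollary 2.8 and Proposition 2.12]. It says that a nonabelian minimal closed ideal of a linearly compact Lie superalgebra is isomorphic to ${\cal O}\hat{\otimes}{\cal S}$. Here ${\cal S}$ is simple and linearly compact, and ${\cal O}$ is an algebra of formal power series in finitely many even and odd variables. Moreover,
$$\mathrm{Der}({\cal O}\hat{\otimes}{\cal S})=\mathrm{Der}({\cal O})\otimes 1+{\cal O}\hat{\otimes}\mathrm{Der}({\cal S}).\eqno(3.6)$$

{\bf Theorem 3.3}. {\it If $R$ is thin, then $R$ is of Cartan type.}
\psp

{\it Proof}. Let ${\cal K}_0$ be the subalgebra in Lemma 3.2, and put
$${\cal K}_{i+1}=\{x\in{\cal K}_i\mid[\A^e,x]\subset{\cal K}_i\}.$$
These are graded ideals of ${\cal K}_0$. They have finite codimension, since $\A^e/{\cal K}_0$ is finite-dimensional. So $\LL=\varprojlim\A/{\cal K}_i$ is a nonzero graded linearly compact Lie superalgebra, in which the image of $\A$ is dense. The derivation $\ptl$ extends to $\LL$. It is surjective, because its image is closed and dense. By simplicity, $R$ embeds in the space $\hat{R}$ of (2.3).

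For homogeneous $x\in\LL$ and $b\in\hat{R}$, set
$$(x\cdot b)[g]=\sum_{j\geq 0}\frac{1}{j!}[\ptl^jx,b[t^jg]].\eqno(3.7)$$
The weights of the $b[t^m]$ are distinct, so $b[t^m]\rightarrow 0$. Hence the series converges uniformly in $x$. For $x=a[t^j]$ with $a\in\hat{R}$, Taylor's formula gives $x\cdot b=a_{(j)}b$.

The finite-dimensional space $R^{(\al)}$ is closed in $\hat{R}^{(\al)}$ for pointwise convergence. So $\A\cdot R\subset R$ implies $\LL\cdot R\subset R$. Thus $b_{(j)}a\in R$ for $b\in\hat{R}$ and $a\in R$, and this product vanishes for large $j$. Skew-symmetry gives $\A\cdot\hat{R}\subset R$, and density gives $\LL\cdot\hat{R}\subset R$. Therefore
$$R=R(\LL,\ptl).\eqno(3.8)$$

Let ${\cal J}$ be a proper closed graded $\ptl$-stable ideal of $\LL$. The elements $a\in R$ with $a[f]\in{\cal J}$ for all $f$ form a proper ideal of $R$, which contains ${\cal J}\cdot R$. So ${\cal J}\cdot R=0$. Modulo any open subspace, $[\LL,a[t^m]]$ vanishes for large $m$. Descending induction on $m$ in (3.7) now gives $[{\cal J},a[t^m]]=0$ for all $a\in R$ and all $m$. Thus ${\cal J}$ is central.

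Replace $\LL$ by its quotient by the center. The proof of (3.8) remains valid. Now $\LL$ is a nonabelian minimal closed ideal in its extension by $\ptl$ and the grading derivation. Hence $\LL\cong{\cal O}\hat{\otimes}{\cal S}$.

Let $\mathfrak{m}$ be the maximal ideal of ${\cal O}$. Then $\mathfrak{m}\hat{\otimes}{\cal S}$ is the unique maximal closed ideal of $\LL$. It is graded, since the grading comes from an action of $\C^\times$ by continuous automorphisms. The largest $\ptl$-stable ideal inside it is also graded, and so is zero. By (3.6), $\ptl$ induces an even derivation $\ptl_0$ of ${\cal O}$, and $\ptl_0$ preserves no nonzero closed ideal inside $\mathfrak{m}$. So $f\mapsto\sum_j(\ptl_0^jf)(0)t^j/j!$ embeds ${\cal O}$ in $\C[[t]]$. If ${\cal O}\neq\C$, then $\ptl_0\mathfrak{m}\not\subset\mathfrak{m}$, and the embedding is onto. Thus $\LL={\cal S}$ or ${\cal S}[[t]].\qquad\Box$

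\section{Conformal Superalgebras of Free-Field Type}

In this section, we assume that $R$ is thick and satisfies (1.3). We begin with an observation:
$$\mbox{$R$ and its nontrivial irreducible modules of finite rank are irreducible over $\A$.}\eqno(4.1)$$
Indeed, suppose that the second alternative of Lemma 2.2 holds. For $M=R$, skew-symmetry forces $a_{(j)}b=0$ for $a,b\in M_1$ and $j>0$, so $R=\mathrm{Cur}\,M_1$. For $M$ of finite rank, $R$ embeds in $\mathrm{Cur}\,gl(M_1)$. On a current algebra, each product $c(z)c'(z')$ is killed by a fixed power of $z-z'$. So $R$ would be thin.

\subsection{Separation of Points}

{\bf Lemma 4.1}. {\it There is an infinite set ${\cal D}$ of positive integers with the following property. For each $\gm$ there is $\gm'$, and then for each $\delta>0$ there is $\es>0$, such that
$$R_{\leq\gm}\subset P(\gm',\es D,\delta D)\qquad\mbox{for all large}\;\;D\in{\cal D}.\eqno(4.2)$$}

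{\it Proof}. Choose $\xi,c,c'$ and ${\cal D}$ so that $\nu(\xi,c,c';D)/D$ has a positive lower bound on ${\cal D}$. Let $\nu_B(D)$ be the maximum of $\nu(\xi,b,b';D)$ over $b,b'\in B$. We claim that, for any fixed $b,b'\in R$,
$$\nu(\xi,b,b';D)\leq K\nu_B(3D/4+K)+K.\eqno(4.3)$$
Let $N$ be the left side, which we may assume to be large. Expand $b$ and $b'$ by (2.5). We obtain a nonzero residue of $\xi\circ\Omega\Omega'$, where $\Omega$ and $\Omega'$ are nested commutators in the variables $z_1,...,z_r$ and $z'_1,...,z'_{r'}$. Up to a factor of bounded degree, the test polynomial is
$$(z_r-z'_{r'})^nz_r^m(z'_{r'})^{m'},\qquad n\geq N-K,\quad n+m+m'\leq D.$$
By $(\ast)$, we can distribute the first power equally among all $z_i-z'_j$, the second among all $z_i$, and the third among all $z'_j$. This changes exponents and degrees only by bounded amounts.

Write $\Omega$ and $\Omega'$ as sums of associative products, and choose a nonzero term. By locality, we can move the first field of the second product next to the first field of the first product. Call their variables $z_i$ and $z'_j$. The test polynomial is divisible by $(z_i-z'_j)^{n/rr'-K}$. Its degree in these two variables is at most
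$$\frac{r+r'-1}{rr'}\,n+\frac{m}{r}+\frac{m'}{r'}+K\leq\frac{3D}{4}+K.$$
Expanding it in the other variables proves (4.3).

Iterating (4.3), we find $\es>0$ with $\nu_B(\delta D/2)\geq\es D$ for large $D\in{\cal D}$. So $P(\be,\es D,\delta D/2+K)$ contains a nonzero element $r_D$ of the weight space on which $\xi$ is supported. Since $R$ is irreducible with finite-dimensional weight spaces, there are finitely many $u_i\in U(\A^e)$, depending only on $\xi$ and $\gm$, such that the $u_ir_D$ span $R_{\leq\gm}$. By the Leibniz rule, $u_iP(\be,N,E)\subset P(\gm',N,E+K)$, where $\gm'$ and $K$ do not depend on $N$ and $E$. This gives (4.2).$\qquad\Box$
\psp

Denote by $\Dlt=\prod_{i<j}(x_i-x_j)$ the Vandermonde polynomial in the variables under consideration. The next lemma is the only place where we use (1.3). Its proof reduces an arbitrary relation to a standard one; compare the study of ideals in the enveloping algebra of the Witt algebra in [IS].
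\psp

{\bf Lemma 4.2}. {\it Let $k>2d$ and $a_1,...,a_k\in R$. There is a function $L(E)=o(E)$ such that $\Dlt^{L(E)}$ kills $a_1(x_1)\cdots a_k(x_k)R_{\leq E}$.}
\psp

{\it Proof}. Call a tensor $\sum f\otimes r_1\otimes\cdots\otimes r_k\in\C[x_1,...,x_k]\otimes R^{\otimes k}$ an {\it $L$-relation} if $\Dlt^L$ kills $\sum f\,r_1(x_1)\cdots r_k(x_k)v$ for all $v\in R_{\leq 2E-L}$. There are two operations on relations.

(i) The sum of $\ptl/\ptl x_i$ and the operator $\ptl$ on the $i$th copy of $R$ takes $L$-relations to $(L+1)$-relations. This is integration by parts.

(ii) A fixed $u\in U$, acting on the $i$th copy of $R$, takes $L$-relations to $(L+K)$-relations. Here $K$ depends only on $u$, $k$ and a bound for the weights of the $r_l$. It suffices to treat $u=b[t^j]$. Let $K'$ bound the locality orders of $b$ with the $r_l$. By the Chinese remainder theorem, there is a polynomial $p(z,x)$ such that
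$$p\equiv\Dlt^K(z-x_i)^j\pmod{(z-x_i)^{K'}},\qquad p\equiv 0\pmod{(z-x_l)^{K'}}\quad\mbox{for}\;\;l\neq i.$$
Now take the commutator of the relation with $\mathrm{Res}_z\,p\,b(z)$.

Since $R$ is simple, there are an even $a\in R$ and some $b\in R$ with $[a_\lmd b]\neq 0$. Let $j_0$ be the least $j$ with $a_{(j)}b\neq 0$. Consider the operators
$$T_f=\rd f\,a(x_1)\cdots a(x_k),\qquad f=(x_1\cdots x_k)^{j_0}g,$$
where $g$ is symmetric of degree $\leq n$. These $g$ form a space whose dimension has order $n^k$. Each $T_f$ maps $R_{\leq 2E}$ into $R_{\leq 2E+K}$. By (1.3), some $T_f$ with $g\neq 0$ and $n=O(E^{2d/k})$ annihilates $R_{\leq 2E}$.

Take the iterated commutator of $T_f$ with $b(z_1),...,b(z_k)$, and multiply by a bounded power of $\Dlt(z)$. By locality, the terms in which two $b$'s act on the same $a$ disappear. The remaining $k!$ terms are equal, because $f$ is symmetric. Thus
$$\sum_{j_1,...,j_k}\frac{\ptl_{x_1}^{j_1}\cdots\ptl_{x_k}^{j_k}f}{j_1!\cdots j_k!}\otimes a_{(j_1)}b\otimes\cdots\otimes a_{(j_k)}b\eqno(4.4)$$
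is an $O(1)$-relation.

Let $v_0\neq 0$ have lowest weight in $R$. By (4.1), some homogeneous $u\in U$ maps $a_{(j_0)}b$ to $v_0$. It annihilates $a_{(j)}b$ for $j>j_0$. By (ii), we get an $O(1)$-relation $h\otimes v_0^{\otimes k}$ with $h\neq 0$ and $\deg h\leq n$. By (4.1) again, $\ptl v_0\in Uv_0$. So (i) and (ii) let us replace $h$ by a partial derivative, at a bounded increase of $L$. After at most $n$ steps, $1\otimes v_0^{\otimes k}$ is an $O(n)$-relation. By (ii), so is $1\otimes a_1\otimes\cdots\otimes a_k$. Since $n=o(E)$, the lemma follows.$\qquad\Box$
\psp

We next obtain associative products from Lie products, in the spirit of Herstein's theory [H]. Write $u^\diamond\in U\otimes U$ for the coproduct of $u\in U$. Let
$$u=a_1[t^{m_1}]\cdots a_p[t^{m_p}],\qquad u'=a_{p+1}[t^{m_{p+1}}]\cdots a_s[t^{m_s}],$$
where empty products are allowed, and let $\Omega=a_1(z_1)\cdots a_s(z_s)c(z)c'(z')$. Then $\Omega^\diamond=\sum_I\Omega_I\otimes\Omega'_I$, summed over the divisions of $\Omega$ into two subwords.
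\psp

{\bf Lemma 4.3}. {\it Let $F(z,z')$ be homogeneous and divisible by $(z-z')^{(2s+1)(s+1)n}$. There is a homogeneous polynomial $G$ of degree $\deg F+\sum m_i$ such that
$$(\rd G\,\Omega)^\diamond=(u\otimes u'+u'\otimes u)(\rd F\,c(z)c'(z'))^\diamond+\sum_I\rd G_I\,\Omega_I\otimes\Omega'_I.\eqno(4.5)$$
Here $G_I$ lies in the ideal generated by the $n$th powers of the differences of variables that are adjacent in $\Omega_I$ or in $\Omega'_I$.}
\psp

{\it Proof}. Put $n'=(s+1)n$. The ideal in question contains the $n'$th power of the difference of any two variables in the same subword. Choose a polynomial $\tau(X)$ of degree less than $2n'$ that is congruent to 1 modulo $(X-1)^{n'}$ and to 0 modulo $X^{n'}$. Put $\tau_i=\tau((z_i-z')/(z-z'))$ and
$$G=F\prod_iz_i^{m_i}\Big(\prod_{i\leq p}\tau_i\prod_{i>p}(1-\tau_i)+\prod_{i\leq p}(1-\tau_i)\prod_{i>p}\tau_i\Big).$$
This is a polynomial divisible by $(z-z')^{n'}$. So the divisions with $c$ and $c'$ in the same subword contribute only to the last sum in (4.5). For any other division, modulo the ideal, we may replace $\tau_i$ by 1 if $a_i$ is in the subword of $c$, and by 0 if it is in the subword of $c'$. What remains is
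$$(u\otimes u'+u'\otimes u)\,\rd F\,(c(z)\otimes c'(z')+c'(z')\otimes c(z)).\qquad\Box$$

\subsection{A Module of Finite Rank}

{\bf Proposition 4.4}. {\it The algebra $R$ has a nontrivial irreducible module that is free of finite rank over $\C[\ptl]$.}
\psp

{\it Proof}. {\it Step 1. Choice of scales}. Consider the integers $k$ for which there are $a_1,...,a_k\in R$ and $\es,C_0>0$ with the following property: for infinitely many $D\in{\cal D}$, there is $v_D\in R_{\leq C_0D}$ such that
$$\Dlt^{\es D}\;\;\mbox{does not kill}\;\;a_1(x_1)\cdots a_k(x_k)v_D.\eqno(4.6)$$
By Lemma 4.1, $k=2$ is such an integer. By Lemma 4.2, all of them are at most $2d$. Fix the largest one, and shrink ${\cal D}$ so that (4.6) holds on all of it.

By maximality and a diagonal argument, there is a sequence $n=n(D)\rightarrow\infty$, with $n=o(D)$, such that for any fixed $b_0,...,b_k\in R$ and all large $D\in{\cal D}$,
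$$\Dlt(z_0,...,z_k)^n\;\;\mbox{kills}\;\;b_0(z_0)\cdots b_k(z_k)R_{\leq(C_0+1)D}.\eqno(4.7)$$
Let $\delta$ in Lemma 4.1 tend to zero sufficiently slowly. We obtain a fixed $\gm'$ and sequences $N,\mu$ with
$$B\subset P(\gm',N,\mu),\qquad n=o(N),\qquad\mu=o(D).\eqno(4.8)$$
Finally, choose a sequence of even integers $\ell$ with $n+\mu=o(\ell)$ and $\ell=o(D)$.

Fix a nonprincipal ultrafilter on ${\cal D}$. From now on, limits and equalities of sequences are understood along it. The sequences of complex numbers form a field $\F$. An element of $R$ is called {\it fixed} if it does not depend on $D$.

{\it Step 2. A representation of $\A$}. Write $x=(x_1,...,x_k)$ and $\Dlt=\Dlt(x)$. The $R$-valued series in negative powers of $x$ form the space $\mathrm{Hom}(\C[x],R)$. It carries commuting actions of $\C[x]$ and $\A$, and $\Dlt$ acts surjectively. Let ${\cal M}$ be the space of sequences of such series, modulo those killed by $\Dlt^e$ for some $e=o(D)$. Each such $\Dlt^e$ acts bijectively on ${\cal M}$.

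Let $\Lambda\{z_1,...,z_s\}$ be the ring of sequences $\Dlt^{-e}G$ with $e=o(D)$ and $G\in\C[x,z_1,...,z_s]$. There is no bound on the degree of $G$. Residues of products of fields against elements of this ring act on ${\cal M}$. Put
$$S=a_2(x_2)\cdots a_k(x_k),\qquad q(t)=(t-x_2)\cdots(t-x_k).$$
Consider a product $b_1(z_1)\cdots b_s(z_s)b_{s+1}(z_{s+1})Sv_D$ with $z_{s+1}=x_1$, in which each $b_i$ is either fixed or a sequence of elements of weight $\leq\mu$. We have the following rule.

\begin{quote}
$(\ast\ast)$ If $b_i$ and $b_{i+1}$ are fixed, then the product is killed in ${\cal M}$ by $(z_i-z_{i+1})^n\prod_{j\leq s}q(z_j)^{\ell/2}$.
\end{quote}
Indeed, $q(x_1)$ divides $\Dlt$, so we may include the factor $q(x_1)^{\ell/2}$ as well. By locality, we can then move $S$ to the place just after $b_{i+1}$. The vectors to the right of $S$ have weight at most $C_0D+o(D)$. So (4.7) applies to $b_i(z_i)b_{i+1}(z_{i+1})S$.

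Let $\kappa\in\Lambda\{t\}$ be the product of $q^\ell$ and the Taylor polynomial of $q^{-\ell}$ at $x_1$ of degree $\ell-1$. Then $\kappa\equiv 1$ modulo $(t-x_1)^\ell$ and $\kappa\equiv 0$ modulo $q^\ell$. Write $\bar{b}(z)=\kappa(z)b(z)$, that is, $\bar{b}[f]=b[\kappa f]$. Let ${\cal N}\subset{\cal M}$ be spanned by the vectors
$$\mathrm{Res}_z\,G\;\bar{b}_1(z_1)\cdots\bar{b}_s(z_s)b_{s+1}(x_1)Sv_D,$$
where $s\geq 0$, all $b_i$ are fixed and $G\in\Lambda\{z_1,...,z_s\}$. Apply $(\ast\ast)$ to all adjacent pairs, and use $n=o(\ell)$. We get
$$b[f]{\cal N}=0\qquad\mbox{if $b$ is fixed and $((t-x_1)q)^{\ell/2}$ divides $f\in\Lambda\{t\}$.}\eqno(4.9)$$
Modulo this polynomial, $\kappa^2\equiv\kappa$, and every derivative of $\kappa$ of fixed positive order vanishes. Hence the operators $\bar{b}[f]$ on ${\cal N}$, with $f\in\Lambda\{t\}$, satisfy (2.1). In particular, $\rho(b[f])=\bar{b}[f]$ for $f\in\C[t]$ is a representation of $\A$.

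We claim that $\rho\neq 0$. Otherwise, Lemma 2.1(c) shows that $\bar{b}[f]{\cal N}=0$ for all $f\in\Lambda\{t\}$. By (4.9), $b[q^\ell f]b'(x_1)Sv_D=0$ in ${\cal M}$ for all fixed $b,b'$ and all sequences $f$. For each $D$, take the polynomial $f$ that requires the highest power of $\Dlt$. We obtain $e=o(D)$ such that $(\Dlt\,q(z))^e$ kills $b(z)b'(x_1)Sv_D$. The polynomial $\Dlt\,q(z)$ is symmetric in $z$ and $x_1$. So, after enlarging $e$, its $e$th power kills $[b(z),b'(x_1)]Sv_D$. By locality, $\Dlt^{2e+K}$ kills this series too. As $a_1$ is a sum of products $b_{(j)}b'$, this contradicts (4.6).

{\it Step 3. Left and right multiplications}. Extend scalars from $\C$ to $\F$ in $R$, $\A$ and $U$. Regard a field $X(y)$ as a linear map from $\F[t]$ to $\mathrm{End}\,{\cal N}$. There are two commuting actions of $\A$ on such fields:
$$(a[f]\otimes 1)X=\mathrm{Res}_zf(z-y)\bar{a}(z)X(y),\qquad(1\otimes a[f])X=-\mathrm{Res}_zf(z-y)X(y)\bar{a}(z).\eqno(4.10)$$
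We claim that, for $r\in B$ and homogeneous $u,u'\in U$,
$$(u\otimes u'+u'\otimes u)\bar{r}=\overline{r'}\qquad\mbox{for some}\;\;r'\in R^{(\wt u+\wt u'+\wt r)}.\eqno(4.11)$$

To see this, consider (2.2) with fixed $b_i$, a sequence $w$, and a sequence of homogeneous complex polynomials $G$ such that $\wt w-\deg G$ is bounded. Then $r'=\rd G\,b_1(z_1)\cdots b_s(z_s)w$ stays in a fixed finite-dimensional space, and so defines an element of $R$ over $\F$. Identity (2.2) remains true on ${\cal N}$ when all fields carry bars. Indeed, expand each $\kappa(z_i)$ at $y$. The main term is $r'[g\kappa^{s+1}]$, which acts as $\overline{r'}[g]$. There are boundedly many other terms. They have smaller weight and contain a derivative of $\kappa$, so they vanish by (4.9).

By linearity, we may assume that $r$ is fixed and that $u,u'$ are monomials. By (4.8), $r$ is a sum of boundedly many homogeneous terms $\rd F\,c(z)c'(z')w$, with $c,c'$ fixed, $\wt w\leq\mu$, and $F$ divisible by $(z-z')^N$. Since $n=o(N)$, Lemma 4.3 applies to each term. Let both sides of (4.5) act on $\bar{w}(y)$ by the formulas (4.10). The last sum gives zero on ${\cal N}$, by $(\ast\ast)$. The other two expressions are computed by the barred form of (2.2). This proves (4.11).

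Choose a finite-dimensional graded subspace $Y\subset\A$ such that $[Y,Y]$ contains a set of generators of $\A$. Fix $r\in B$. Consider the elements $u\in U$ of weight $\al$ that satisfy
$$(u\otimes g+g\otimes u)\bar{r}=0\qquad\mbox{for all}\;\;g\in\F 1+Y+[Y,Y].\eqno(4.12)$$
By (4.11), they form a subspace of finite codimension. This codimension is zero if $\al$ is sufficiently negative.

For such $u$, put $X=(u\otimes 1)\bar{r}=-(1\otimes u)\bar{r}$. Then (4.12) says that $(1\otimes g)X=(g\otimes 1)X$. For $g,g'\in Y$, using this twice gives $(1\otimes[g,g'])X=-([g,g']\otimes 1)X$. Using it for $[g,g']$ gives the opposite sign. So $(1\otimes[Y,Y])X=0$, and hence $(1\otimes\A)X=0$. In other words,
$$(u\otimes 1)\bar{r}\;\;\mbox{vanishes on}\;\;{\cal N}'=\rho(\A){\cal N}.\eqno(4.13)$$

{\it Step 4. A module with weights bounded below}. Let $V^{(\al)}$ be spanned by the restrictions to ${\cal N}'$ of the fields
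$$\ptl_y^i\big((u\otimes 1)\bar{r}\big),\qquad r\in B,\quad i+\wt u+\wt r=\al.$$
By Step 3, $V^{(\al)}$ is finite-dimensional, and is zero for $\al$ sufficiently negative. The first action in (4.10) and $\ptl=\ptl_y$ make the external direct sum $V=\bigoplus_\al V^{(\al)}$ an $R$-module. It is nontrivial. Otherwise $\rho(\A)^3=0$, which is impossible because $\A$ is perfect and $\rho\neq 0$.

Take $X\in V$ with $\A X\neq 0$. The submodule $V'$ generated by $\A X$ is finitely generated, by Lemma 2.1(b), and satisfies $\A V'=V'$. So it has an irreducible quotient $M$ with $\A M=M$. Such a module is torsion-free.

{\it Step 5. The rank of $M$ is finite}. Call the elements of $U\otimes B$ {\it words}. For $Z=(\rd G\,b_1(z_1)\cdots b_s(z_s))\otimes r$, put
$$Z[f]=\rd G(z_1-y,...,z_s-y)f(y)\,b_1(z_1)\cdots b_s(z_s)r(y)\in U.$$
Then $\wt Z[t^m]=\wt Z-m-1$, and the $Z[f]$ span $U\A$. A word $Z=u\otimes r$ defines the element $(u\otimes 1)\bar{r}$ of $V$, whose value at $f$ is $\rho(Z[f])$. Moreover, $Z[f]$ acts on $V$ by $X(y)\mapsto\rho(Z[f(t-y)])X(y)$. So the action of $Z[f]$ on $M$ depends only on $f$ and the image of $Z$ in $V$.

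Let $h$ be the lowest weight of $M$, and let $\xi\neq 0$ be a functional supported on $M^{(h)}$. Suppose that $v\in M^{(\gm)}$ satisfies
$$\xi(Z[f]v)=0\qquad\mbox{for all $f$ and all words $Z$ of weight}\;\leq\be.\eqno(4.14)$$
We show that $v=0$. Let $Z$ be any homogeneous word, let $a\in B$, and put $Z_j=Z[t^j]\otimes a$. Then
$$Q(\lmd,\lmd')=\xi\big(Z[e^{\lmd t}]\,a[e^{\lmd't}]\,v\big)=\sum_{j\geq 0}\frac{\lmd^j}{j!}\,\xi\big(Z_j[e^{(\lmd+\lmd')t}]\,v\big)\eqno(4.15)$$
is a homogeneous polynomial of degree $\wt Z+\wt a+\gm-h-2$. The functional $\xi$ vanishes on the image of any operator of positive weight. So every monomial of $Q$ has degree at least $\wt Z-1$ in $\lmd$. By (4.14), only words with $\wt Z_j>\be$ contribute on the right. So $Q$ is divisible by a power of $\lmd+\lmd'$ with exponent greater than $\be+\gm-h-1$. Since $\wt a\leq\be$, the two exponents add up to more than the degree. Hence $Q=0$.

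It follows that $a[f]v$ lies in $\{v'\in M\mid\xi(U\A v')=0\}$. This is a proper submodule, so it is zero. Thus $\A v=0$, and $v$ lies in the same submodule. So $v=0$.

For homogeneous $Z$ and given $\gm$, at most one monomial $f$ matters in (4.14). Therefore $\dim M^{(\gm)}\leq\dim V_{\leq\be}$ for all $\gm$, and $M$ is free of finite rank over $\F[\ptl]$.

Finally, we return to $\C$. An $R$-module structure on a given weighted free module of finite rank is determined by the action of $B$, that is, by finitely many coefficients. These are subject to polynomial equations over $\C$. We have found a nonzero solution over $\F$. By the Nullstellensatz, there is one over $\C$. Taking a subquotient as in Step 4 completes the proof.$\qquad\Box$

\subsection{Identification}

{\bf Theorem 4.5}. {\it If $R$ is thick and of polynomial growth, then $R$ is of free-field type.}
\psp

{\it Proof}. Take $M$ as in Proposition 4.4. Then $R\subset gc(M)=M\otimes M^\vee$. A nonzero graded submodule of $M^\vee$ has zero annihilator in $M$. So it has full rank, and it contains $M'=\A M^\vee$. Thus $M'$ is irreducible. The same argument identifies $M$ with $\A(M')^\vee$. By (4.1), both $M$ and $M'$ are irreducible over $\A$.

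On a free module of finite rank, a product $a(z)b(z')$ is killed by a power of $z-z'$ that does not depend on the vector. By Lemma 4.1, any element of $R$ is a sum of terms $(\rd F\,c(z)c'(z'))^\diamond w$ with $w\in R$. Here $c,c'$ have bounded weight, and $F$ is divisible by as high a power of $z-z'$ as we wish. Only the terms $c\otimes c'$ and $c'\otimes c$ of the coproduct then act nontrivially, so $R\subset M\otimes M'$. Moreover, Lemma 4.3 with $u'=1$ gives
$$(u\otimes 1+1\otimes u)R\subset R\qquad\mbox{for all}\;\;u\in U.\eqno(4.16)$$

A nonzero homogeneous $\A$-homomorphism between modules in $\{M,M'\}$ matches their lowest weights. Its commutator with $\ptl$ is an $\A$-homomorphism of a different weight, and so is zero. By Schur's lemma, the commutant of $\A$ on $M$ is $\C$ or $\C+\C J$, with $J$ odd and $J^2=1$. By transposition, the commutant on $M'$ is of the same kind. We now apply the graded Jacobson density theorem.

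Suppose that there is no isomorphism, even or odd, from $M$ to $M'$. By density and (4.16), $R$ is a $U\otimes U$-submodule of $M\otimes M'$. If the commutant is $\C$, this module is irreducible, and $R$ is (F1). Otherwise, the module is the sum of two irreducible submodules, the eigenspaces of conjugation by $J$. Since $R$ supercommutes with $J$, it is (F2).

Suppose that $M\cong M'$. An isomorphism defines an invariant conformal bilinear form on $M$. It is unique up to a scalar among invariant forms of its parity, so it is supersymmetric or skew-supersymmetric. In this case $J$ cannot exist. If it did, we could take the form to be even. The adjoint $J^*$ would be a multiple of $J$, and $J^{**}=J$ would give $J^*=\pm J$. Then $1=(J^2)^*=-(J^*)^2=-1$. Hence $U$ acts densely on $M$. Since $R$ preserves the form, it lies in $S^2M$ or $\Lambda^2M$. By (4.16), it is a $gl(M)$-submodule. Both squares are irreducible over $gl(M)$, so $R$ is (F3).$\qquad\Box$

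\section{The Classification}

Every $R$ is thin or thick. So Theorems 3.3 and 4.5 prove the Main Theorem. In this section, we make the answer explicit for conformal algebras with the weights that occur in [X].

Denote by $w_{1+\infty}$ the free $\C[\ptl]$-module on $J^0,J^1,J^2,...$ with
$$[J^i{}_\lmd J^j]=(i\ptl+(i+j)\lmd)J^{i+j-1},\qquad\wt J^i=i+1.\eqno(5.1)$$
It is the associated graded algebra of $gc_1$.
\psp

{\bf Corollary 5.1}. {\it Let $R$ be a finitely generated simple weighted conformal algebra of polynomial growth whose weights are positive integers. Then $R$ is isomorphic to one of
$$\mathrm{Cur}\,\mathfrak{g},\qquad\mathrm{Vir},\qquad w_{1+\infty},\qquad gc_{N,P},\qquad oc_{N,P},\qquad spc_{N,P},$$
where $\mathfrak{g}$ is a finite-dimensional simple Lie algebra and $P$ is nondegenerate and homogeneous. In particular, the weight multiplicities of $R/\ptl R$ are bounded.}
\psp

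{\it Proof}. In Theorem 4.5, the irreducible module $M$ now has a single parity. This gives the last three families. So let $R=R(\LL,\ptl)$ be as in Theorem 3.3.

Since $\ptl$ is surjective, every homogeneous element of $\ker\ptl\subset\LL$ has the form $b[1]$ with $b\in\hat{R}$. We have $[b[1],b'[1]]=(b_{(0)}b')[1]$ and $b_{(0)}b'\in R$. So the closed derived algebra of $\ker\ptl$ has nonnegative weights and finite-dimensional weight spaces. It is therefore an inverse limit of finite-dimensional Lie algebras. Consequently,
$$\mbox{$\ker\ptl$ has no infinite-dimensional simple closed subquotient.}\eqno(5.2)$$

Suppose that $\LL={\cal S}[[t]]$. Taylor expansion with respect to $\ptl$ lets us assume that $\ptl=-d/dt$. Then $\ker\ptl={\cal S}$ is finite-dimensional, and $R=\mathrm{Cur}\,{\cal S}$.

Suppose that $\LL={\cal S}$. A map of weight 1 cannot be surjective on a nonzero finite-dimensional graded space. So ${\cal S}$ is infinite-dimensional. By Cartan's classification (cf. [G]), it is one of the algebras $W_n,S_n,H_n,K_n$ of formal vector fields. Their outer derivations form a space of dimension at most one. Since $\ptl$ is the commutator of the grading derivation with $\ptl$, it is inner. It does not vanish at the origin, for otherwise it would act surjectively on the graded tangent space.

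We can therefore straighten $\ptl$. For $W_n$, $S_n$ and $H_n$, it becomes a coordinate vector field in standard coordinates. For $K_n$, with contact form $dz-\sum p_idq_i$, it becomes $\ptl/\ptl z$ or $\ptl/\ptl q_1$. In these five cases, $\ker\ptl$ has the subquotient
$$W_{n-1},\qquad S_{n-1},\qquad H_{n-2},\qquad H_{n-1},\qquad K_{n-2},$$
respectively. By (5.2), only $W_1=K_1$ and $H_2=S_2$ remain. The first gives $\mathrm{Vir}$.

For $H_2$, choose a homogeneous coordinate $t$ with $\ptl t=-1$, and let $p$ be the Hamiltonian of $\ptl$ vanishing at the origin. The elements $J^i[f]=f(t)p^i$ of $\hat{R}$ have the brackets (5.1), and weights $2+(i-1)\wt p$. They are products, so they lie in $R$. The assumptions on the weights force $\wt p=1$. The homogeneous elements of $\ker\ptl$ are spanned by the Hamiltonians $t,p,p^2,...$. So $\hat{R}$ is the sum of $w_{1+\infty}$ and a line of weight 0. Hence $R=w_{1+\infty}.\qquad\Box$
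\psp

{\bf Remark 5.2}. (a) Conversely, every algebra of free-field type is simple. Write $m\cdot m'$ for the natural projection of $m\otimes m'$ to the algebra, and let $j$ be large. For $0\neq v\in M$ and a suitable $m'$, the leading coefficient in $\lmd$ of $(m\cdot\ptl^jm')_\lmd v$ is a nonzero multiple of $m$. So $v$ generates $M$. For a nonzero element $x$ of an ideal $I$ and a suitable $m$, the leading coefficient of $[(\ptl^jm\cdot m')_\lmd x]$ is $m_*\cdot m'$, with $m_*\neq 0$ independent of $m'$. Hence the elements $m_*$ with $m_*\cdot M'\subset I$ form a nonzero submodule of $M$, and $I$ is the whole algebra.

(b) The definition of finite growth in [X] also admits algebras that are not finitely generated, and algebras whose weights are not bounded below. These are not treated here. For superalgebras of Cartan type, Theorem 3.3 recovers $R$ from the graded pair $(\LL,\ptl)$. We have not tabulated these pairs, and our proofs do not use the classification of simple linearly compact Lie superalgebras.

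\vspace{0.8cm}

\noindent{\Large \bf References}

\begin{description}

\item[{[BDK]}] B. Bakalov, A. D'Andrea and V. G. Kac, Theory of finite pseudoalgebras, {\it Adv. Math.} {\bf 162} (2001), 1-140.

\item[{[Bl]}] R. E. Block, Determination of the differentiably simple rings with a minimal ideal, {\it Ann. of Math.} {\bf 90} (1969), 433-459.

\item[{[BKL]}] C. Boyallian, V. G. Kac and J. I. Liberati, On the classification of subalgebras of $\mathrm{Cend}_N$ and $gc_N$, {\it J. Algebra} {\bf 260} (2003), 32-63.

\item[{[CLY]}] H. Chen, M. Liu and Y. Yang, Finite conformal models and the Kac--van de Leur conjecture, arXiv:2611.29212.

\item[{[DK]}] A. D'Andrea and V. G. Kac, Structure theory of finite conformal algebras, {\it Selecta Math. (N.S.)} {\bf 4} (1998), 377-418.

\item[{[DeK]}] A. De Sole and V. G. Kac, Subalgebras of $gc_N$ and Jacobi polynomials, arXiv:math-ph/0112028.

\item[{[FK]}] D. Fattori and V. G. Kac, Classification of finite simple Lie conformal superalgebras, {\it J. Algebra} {\bf 258} (2002), 23-59.

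\item[{[G]}] V. Guillemin, Infinite dimensional primitive Lie algebras, {\it J. Differential Geom.} {\bf 4} (1970), 257-282.

\item[{[H]}] I. N. Herstein, {\it Topics in Ring Theory}, University of Chicago Press, 1969.

\item[{[IS]}] N. K. Iyudu and S. J. Sierra, Enveloping algebras with just infinite Gelfand--Kirillov dimension, {\it Ark. Mat.} {\bf 58} (2020); arXiv:1905.07507.

\item[{[K1]}] V. G. Kac, {\it Vertex Algebras for Beginners}, 2nd ed., University Lecture Series {\bf 10}, AMS, 1998.

\item[{[K2]}] ---, The idea of locality, arXiv:q-alg/9709008.

\item[{[Ko]}] P. Kolesnikov, Simple associative conformal algebras of linear growth, arXiv:math/0409378.

\item[{[M]}] O. Mathieu, Classification of simple graded Lie algebras of finite growth, {\it Invent. Math.} {\bf 108} (1992), 455-519.

\item[{[R]}] A. Retakh, On associative conformal algebras of linear growth, arXiv:math/0005258.

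\item[{[X]}] X. Xu, Simple conformal superalgebras of finite growth, arXiv:math/9911190.

\item[{[XYL]}] M. Xu, H. Yu and L. Luo, Classification of uniformly bounded simple Lie conformal algebras with upper bound one, arXiv:2503.06694.

\item[{[Z]}] E. Zelmanov, Idempotents in conformal algebras, in {\it Proceedings of the Third International Algebra Conference}, Kluwer, 2003.

\end{description}
\end{document}
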